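\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\sm}{\smallsetminus}
\newcommand{\es}{\emptyset}
\newcommand{\sub}{\subseteq}
\newcommand{\torso}[2]{#1\langle #2\rangle}
\def\td{tree-decom\-po\-si\-tion}

\title{A canonical graph minor structure theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the structure theorem of Robertson and Seymour can be made to respect all the symmetries of a graph. Every graph without a $K_h$ minor has a canonical \td\ of bounded adhesion in which every torso either has bounded tree-width or has a near-embedding that is canonical too: automorphisms preserve its apex set, permute its vortices and their bags, and act on its surface by homeomorphisms. All bounds depend on $h$ only.
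\end{abstract}

\section{Introduction}

A \emph{near-embedding} of a graph in a surface is, roughly, a drawing whose crossings are confined to the edges at a few \emph{apex} vertices and to a few narrow rings, the \emph{vortices}, each glued to the boundary of a face. The structure theorem of Robertson and Seymour~\cite{GM16} says that every graph without a $K_h$ minor has a \td\ whose torsos have near-embeddings, with all parameters bounded in terms of~$h$. See~\cite{GSW} for polynomial bounds and for a survey of its uses.

The classical models for this theorem respect symmetry. Tutte's decomposition of a graph into 3-connected components is \emph{canonical}: it commutes with isomorphisms. So does the embedding of a 3-connected planar graph in the sphere, by Whitney's theorem. The theory of graph minors, by contrast, depends on arbitrary choices in two places. The first is the decomposition of a graph into its tangles~\cite{GM10}. This was made canonical by Carmesin, Diestel, Hamann and Hundertmark~\cite{CDHH}. The second is the description of the graph around each tangle, where one has to choose the apex vertices, the surface, the drawing, the vortices and their bags.

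Several substitutes for a canonical structure theorem have been found. Grohe and Marx~\cite{GroheMarx} and Grohe~\cite{GroheBook} construct invariant \emph{treelike} decompositions, in which the tree is replaced by an acyclic digraph encoding many decompositions at once. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{LPPS1,LPPS2}, whose work is closest to ours, show that a highly unbreakable graph with an excluded minor splits canonically into a part with few automorphisms and a part of bounded tree-width. Esperet, Giocanti and Legrand-Duchesne~\cite{EGL} have a canonical structure theorem for infinite quasi-transitive graphs, which leaves finite torsos undecomposed. For recent canonical decompositions along small separators see~\cite{BCKP}.

In this paper we make the structure theorem itself canonical (Theorem~\ref{main}):
\begin{quote}\em
Every graph without a $K_h$ minor has a canonical \td\ of bounded adhesion in which every torso has either bounded tree-width or a canonical near-embedding with bounded parameters.
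\end{quote}
The bounds do not depend on the automorphism group, which may be arbitrarily large. Thus, on the surface part of a torso, the symmetries of the graph are symmetries of the surface. We do not decompose the torsos of bounded tree-width any further. Long cycles show that they cannot, in general, be cut canonically into parts of bounded size.

The proof starts from an arbitrary near-embedding around a tangle. In Section~\ref{sec:apex} we extract an invariant apex set by a vote among its images under the group. In Section~\ref{sec:surface} we show that a simplest near-embedding of the remaining graph is respected by all automorphisms, except in the vicinity of boundedly many points. In Section~\ref{sec:vortex} we turn these vicinities into invariant vortices. The theorem of~\cite{CDHH} then enables us, in Section~\ref{sec:global}, to assemble the local structures into a tree.

Graphs are finite and simple, and surfaces are closed and connected unless we speak of their boundary. For undefined terms see~\cite{Diestel,MT}. Throughout, $G$ is a graph without a $K_h$ minor, and $\Gamma$ is a finite group acting on it by automorphisms. An object is \emph{invariant} if $\Gamma$ maps it to itself. A quantity is \emph{bounded} if it is at most some function of~$h$.

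\section{Torsos, tangles and near-embeddings}\label{sec:prelim}

The \emph{torso} $\torso GU$ of $G$ on a set $U\sub V(G)$ is the graph on $U$ in which two vertices are adjacent if they are joined by a path in $G$ with no inner vertex in~$U$. The \emph{trace} of a vertex set is its intersection with~$U$. Connected sets have connected or empty traces. A \emph{model} of a graph is a family of branch sets exhibiting it as a minor.

\begin{lem}\label{lift}
If every component of $G-U$ has at most three neighbours, then every model of a triangle-free graph in $\torso GU$ is the trace of a model in~$G$.
\end{lem}

\begin{proof}
Let $F$ be a component of $G-U$. If two of its neighbours lie in the same branch set, add $F$ to that set. Otherwise, among the at most three branch sets containing its neighbours, one is incident with all the edges required between them. Add $F$ to that one.
\end{proof}

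A tangle of order $\theta$ selects, for every set $Y$ of fewer than $\theta$ vertices, the component $\beta(Y)$ of $G-Y$ to which it points, and $Y\sub Y'$ implies $\beta(Y')\sub\beta(Y)$. Conversely, any such selection for all sets of fewer than $3\theta$ vertices defines a tangle of order~$\theta$. Until the end of Section~\ref{sec:vortex}, the order of our tangle will be the last constant to be chosen, so $\beta$ will be defined wherever we use it.

A connected set $K$ with few neighbours is \emph{small} if $K\ne\beta(N(K))$. A \emph{$q$-patch} is a small connected set with at most $q$ neighbours. A set is \emph{$q$-big} if it meets $\beta(Y)$ whenever $|Y|\le q$. Thus no $q$-big set lies in a $q$-patch, and two $q$-big sets cannot be separated by $q$ vertices. We write $N[K]:=K\cup N(K)$.

We use the grid theorem in two forms~\cite{GM10,RST}. Graphs of large tree-width have large grid minors. And for all $n$ and~$q$, given a tangle of large enough order, there is a model of the $n\times n$ grid whose branch sets are $q$-big. In the other direction, a model of the $3\theta\times3\theta$ grid defines a tangle of order $\theta$ for which every $\beta(Y)$ contains a row.

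Among the smallest sets $Y$ separating two vertex sets $X$ and $X'$ there is a unique one for which the set of vertices reachable from $X$ in $G-Y$ is minimal. We call it the $X$--$X'$ separator \emph{closest} to~$X$. It may meet $X$ and~$X'$.

We shall need the following standard facts about surfaces. By \emph{genus} we always mean Euler genus.
\begin{enumerate}[(S1)]\itemsep=0pt
\item The genus of a graph is additive over its blocks. The genera of disjoint subsurfaces of a surface sum to at most its genus~\cite{MT}.
\item If a connected graph is drawn in a surface, then capping a regular neighbourhood of it with discs yields a 2-cell embedding. The genus decreases unless the given drawing was 2-cell already~\cite{MT}.
\item An induced non-separating cycle of a planar graph bounds a face in every plane drawing~\cite{MT}.
\item Graphs of bounded genus and diameter have bounded tree-width~\cite{Eppstein}.
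\item Call a cycle drawn in an annulus \emph{essential} if it is not contractible there. For every $n$, a graph in an annulus with enough disjoint essential cycles and enough disjoint paths between the two boundary circles has a model of $C_n\Box P_n$ in which every copy of $C_n$ contains an essential cycle~\cite{GM3,GuTamaki}. Here $P_n$ has $n$ vertices.
\end{enumerate}

Since an automorphism may rotate a vortex, the bags of our vortices will be arranged in a cycle. Adding one of them to all the others yields the usual linear arrangement.

\begin{defi}\label{near}
A \emph{$k$-near-embedding} of a graph $F$ consists of
\begin{enumerate}[\rm(i)]\itemsep=0pt
\item a set $A$ of at most $k$ vertices;
\item a subgraph $F_0$, 2-cell embedded in a surface of genus at most~$k$, with $l\le k$ distinguished faces bounded by disjoint cycles $C_1,\dots,C_l$;
\item disjoint subgraphs $F_1,\dots,F_l$ with $F-A=(F_0-A)\cup F_1\cup\dots\cup F_l$ and $V(F_i)\cap V(F_0)=V(C_i)\sm A$;
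\item for every $i$ and every $x\in V(C_i)$ a \emph{bag} $B_x\sub V(F_i)$ of size at most~$k$, containing $x$ unless $x\in A$. Every edge of $F_i$ lies in a bag, and for every $v\in V(F_i)$ the set $\{x: v\in B_x\}$ is non-empty and connected in~$C_i$.
\end{enumerate}
It is \emph{equivariant} under a group acting on $F$ if this group preserves $A$ and~$F_0$, its action on $F_0$ extends to an action on the surface by homeomorphisms permuting the distinguished faces, it permutes the $F_i$ accordingly, and $\gamma B_x=B_{\gamma x}$ for all $\gamma$ and~$x$.
\end{defi}

Most of our work will go into the following local result.

\begin{thm}\label{local}
There are bounded $k_0$ and $\theta$ such that, for every invariant tangle of order $\theta$ in~$G$, there is an invariant set $U\sub V(G)$ for which every component of $G-U$ is a $k_0$-patch and $\torso GU$ has an equivariant $k_0$-near-embedding.
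\end{thm}

Until this is proved, we fix an invariant tangle of large order in~$G$.

\section{Charts and cylinders}\label{sec:charts}

Let us give the non-canonical near-embeddings from which we start a different name. A \emph{chart} with bound $p$ consists of a set $A\sub V(G)$, a $5p$-big set $V_0\sub\beta(A)$ of \emph{nodes}, disjoint non-empty subgraphs $W_1,\dots,W_l$ of $G[\beta(A)]$, its \emph{vortices}, and a drawing in a surface~$\Sigma$, as follows.
\begin{enumerate}[(C1)]\itemsep=0pt
\item Every edge of $G-A$ at a vertex of $W_i-V_0$ lies in~$W_i$.
\item Every component of $G-A-V_0-\bigcup_i V(W_i)$, called a \emph{flap}, has at most three neighbours outside~$A$.
\item Let $J$ be the graph on $V_0$ in which two nodes are adjacent if they are joined by an edge outside the vortices or are neighbours of the same flap. Let $H$ arise from $J$ by adding for each $i$ a vertex $\omega_i$ joined to the nodes in~$W_i$. Then $H$ is drawn in~$\Sigma$.
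\item However the cyclic order of the nodes around $\omega_i$ is cut into two intervals, $W_i$ has no $p+1$ disjoint paths between them.
\item The \emph{weight} of the chart, the sum of $|A|$, $l$ and the genus of~$\Sigma$, is at most~$p$.
\end{enumerate}
Note that $H$ is connected and that flaps are small. Put $\Omega:=\{\omega_1,\dots,\omega_l\}$. A set is \emph{vortex-free} if it avoids $A$ and the vortices. The nodes of a connected vortex-free set, its trace, are connected in~$J$.

In these terms, the local structure theorem \cite[(3.1)]{GM16} reads as follows. The $5p$-bigness of $V_0$ comes from the centrality of the segregation given there, and the last sentence from the discs that hold its small societies.

\begin{thm}[Robertson and Seymour]\label{RS}
For every $h$ there is a $p$ such that every tangle of large enough order in a graph without a $K_h$ minor has a chart with bound~$p$. Its drawing can be extended by adding, for every triple of nodes that are the neighbours of some flap, one new vertex joined to these three.
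\end{thm}

We fix $p\ge1$ so that this holds even with $h':=h+\binom h2$ in place of~$h$. All charts will have bound~$p$. The lemmas in this section hold for any chart of any graph.

Let $Z,Z'$ be disjoint connected vortex-free sets, each containing a node. By \emph{lanes} we mean internally disjoint $Z$--$Z'$ paths in $G-A$ each of which has a node as an inner vertex. Contract the traces of $Z$ and $Z'$ to points $z,z'$ of~$\Sigma$. A \emph{strip} is a sequence of vortex-free lanes whose traces run side by side from $z$ to $z'$ through a closed disc that is bounded by the first and the last of them and avoids~$\Omega$.

\begin{lem}\label{strip}
For all $m,n$ there is an $a$ such that, for any set $M$ of at most $m$ nodes, any $a$ lanes include a strip of $n$ lanes with no node of $M$ in the interior of its disc.
\end{lem}

\begin{proof}
Consider $t$ internally disjoint arcs between two points of~$\Sigma$. By Euler's formula at least $t-p$ of their faces are discs, and so at least $t-2p$ are discs bounded by just two arcs. Hence, if we forbid a given number of further points and $t$ is large, there is a long run of consecutive such discs avoiding them. It therefore suffices to show that only boundedly many lanes meet vortices.

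Suppose that for many lanes the first vortex met is~$W_1$. They meet it in nodes, so their initial segments extend to arcs from $z$ to~$\omega_1$. We find $p+3$ of these side by side in a disc that avoids $z'$ and all the other~$\omega_i$. The nodes of $W_1$ in this disc form an interval around~$\omega_1$. Each of the $p+1$ inner lanes has to leave the disc, and it can do so only by a path in $W_1$ from this interval to its complement. This contradicts~(C4).
\end{proof}

We measure distances by a crude version of the metric of~\cite{GM11}. A \emph{$q$-link} is either the vertex set of a face of~$H$, or a set $N[K]\sm A$ where $K\sub\beta(A)$ is a $q$-patch. A \emph{chain} is a sequence of links in which consecutive links share a vertex of~$H$. The \emph{$q$-distance} of two vertices of $H$ is the least number of $q$-links in a chain from one to the other.

\begin{cor}\label{avoid}
For all $m,q,r$ there is an $a$ such that, for any set $M$ of at most $m$ nodes, any $a$ lanes include one none of whose inner nodes is joined to $M\cup\Omega$ by a chain of at most $r$ $q$-links avoiding $Z\cup Z'$.
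\end{cor}

\begin{proof}
Take the middle lane of a very wide strip from Lemma~\ref{strip}. A face cannot cross a lane. A link $N[K]\sm A$ avoiding $Z\cup Z'$ is connected and meets at most $q$ lanes, since each of these meets~$N(K)$. So a chain from the middle lane advances by at most $q+2$ lanes with each link, and cannot leave the disc.
\end{proof}

Our next lemma is the known fact that vortices have bounded `bidimensionality'~\cite{TW}.

\begin{lem}\label{bidim}
There is a bounded $\ell\ge3$ such that $G-A$ has no model of the $\ell\times\ell$ grid all whose branch sets are $5p$-big and meet vortices.
\end{lem}

\begin{proof}
By (C4) and~\cite{GM9}, every vortex has a path-decomposition of adhesion at most~$p$ with one part for each of its nodes, containing that node, in their order around~$\omega_i$. Let $U$ consist of the nodes and all these adhesion sets. Each part has at most $2p+1$ vertices in~$U$, and the components of $G-A-U$ are small. So the trace on $U$ of a model as above is a model in $\torso{(G-A)}U$, and its branch sets still meet vortices.

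Contract every vertex outside the vortices onto a vortex node in its branch set, or delete it if it lies in no branch set. In what becomes of~$H$, every node is adjacent to~$\Omega$. Add a cycle through the neighbours of each~$\omega_i$. By (S4), applied to each component, the resulting graph has bounded tree-width. In a \td\ witnessing this, replace every node by the vertices of $U$ in its part. This gives a \td\ of bounded width of a graph that has our grid as a minor.
\end{proof}

An \emph{$n$-cylinder} is a model of $C_{2\ell}\Box P_n$ with $5p$-big branch sets. Its \emph{rings} and \emph{columns} are the unions of the branch sets of the copies of $C_{2\ell}$ and of~$P_n$, respectively.

\begin{lem}\label{rings}
There is a bounded $b$ such that fewer than $b$ rings of any cylinder in $G-A$ meet vortices.
\end{lem}

\begin{proof}
Otherwise choose $\ell^2$ branch sets meeting vortices, on rings that are far apart. Run $\ell$ disjoint strands along the cylinder, in alternate columns. Within any one ring all the strands can move simultaneously by one column. So between two chosen branch sets we can rotate them at will, and make the $(i\ell+j)$th of these sets lie on the $j$th strand. Using further rings to join neighbouring strands, we obtain a model excluded by Lemma~\ref{bidim}.
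\end{proof}

Put $L:=3b+2$. An \emph{$m$-sheaf} consists of $m$ disjoint $L$-cylinders and two connected sets $B,B'$ avoiding them, such that $B$ is adjacent to all their first rings and $B'$ to all their last rings. The sets $B$ and $B'$ may meet.

\begin{lem}\label{sheaf}
There is no $(p+3)$-sheaf in $G-A$.
\end{lem}

\begin{proof}
In each cylinder of such a sheaf choose three consecutive vortex-free rings, other than the first and the last. Add the earlier rings to $B$ and the later ones to~$B'$. The chosen rings have traces that model $C_{2\ell}\Box P_3$ in~$J$. The nodes of~$B$, together with the $\omega_i$ of the vortices it meets, are connected in~$H$, and likewise for~$B'$. Contract these two sets to a single vertex, using a new handle if necessary. We obtain a graph of genus at most $p+2$ with $p+3$ non-planar blocks, contrary to~(S1).
\end{proof}

\section{Apex vertices and small separations}\label{sec:apex}

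Some apex vertices of a chart may be dispensable; compare~\cite{DT}. Sheaves enable us to retain an invariant set that contains all those which matter.

\begin{lem}\label{apex}
There are a bounded $m_0\ge2$ and an invariant set $A^*$ of at most $3p$ vertices such that $G-A^*$ contains no $m_0$-sheaf.
\end{lem}

\begin{proof}
Let $A$ be the apex set of some chart. As our tangle is invariant, every $\gamma A$ is the apex set of a chart too. Let $A^*$ consist of the vertices that lie in $\gamma A$ for more than a third of all $\gamma\in\Gamma$. Then $|A^*|\le3p$, and any two vertices outside $A^*$ are both avoided by some~$\gamma A$.

Suppose $G-A^*$ contains a huge sheaf. A tree with very many leaves contains a subdivided star or comb whose leaves or teeth are many of those leaves. Applying this twice, we obtain a large sheaf in which each of $B$ and~$B'$, with one edge to every cylinder, is such a star or comb. Choose $\gamma A$ so as to avoid the at most two centres of stars. Deleting $\gamma A$ destroys at most $2p$ cylinders or legs, and it cuts the spine of each comb into at most $p+1$ pieces. So a $(p+3)$-sheaf survives, contrary to Lemma~\ref{sheaf}.
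\end{proof}

Next, we dispose of the separations of order at most~3. Our treatment of crossing 3-separations follows Grohe~\cite{GroheQ4}. If every component of $G-A^*-U$ is small and has at most three neighbours in~$U$, then $Y\mapsto\beta(A^*\cup Y)\cap U$ defines a tangle of large order in $\torso{(G-A^*)}U$. Patches in such a torso refer to this tangle.

\begin{lem}\label{reduce}
There is an invariant set $U^*$ such that every component of $G-A^*-U^*$ is small and has at most three neighbours in~$U^*$, and such that $G^*:=\torso{(G-A^*)}{U^*}$ is 3-connected. Every 3-patch of $G^*$ is a vertex, an edge or a triangle whose vertices have degree~3, and distinct 3-patches have distinct neighbourhoods.
\end{lem}

\begin{proof}
Let $G_3$ be the 3-connected component of $G-A^*$, in the sense of Tutte, to which our tangle points. It is an invariant torso.

Let $K,K'$ be distinct maximal 3-patches of $G_3$ that meet or are adjacent. By maximality, $|N(K\cup K')|\ge4$. Submodularity gives $|N(K\cap K')|\le2$, so $K\cap K'=\es$. Now $|N(K\cup K')|\ge4$ implies that each of $K,K'$ contains only one neighbour of the other. So they are joined by a single edge. Let $U^*$ consist of the ends of all such edges and of the vertices of $G_3$ that lie in no 3-patch.

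Let $K$ be a maximal 3-patch with neighbours $y_1,y_2,y_3$. Put $z_i:=y_i$ if $y_i$ lies in no 3-patch, and otherwise let $z_i$ be the unique neighbour of $y_i$ in~$K$. Then $K\cap U^*\sub\{z_1,z_2,z_3\}$, and the components of $K\sm U^*$ have their neighbours among the~$z_i$. This proves the assertion about components. Being a torso of~$G_3$, the graph $G^*$ is 3-connected.

A vertex $x\in K\cap U^*$ can be adjacent in $G^*$ only to the $y_i$ with $z_i=x$ and to the $z_i\ne x$. So it has degree~3 and is adjacent to all of these. A 3-patch $F$ of $G^*$ is the trace of a 3-patch of~$G_3$, so it lies in some $K\cap U^*$ and has the form claimed. Finally, any $x\in F$ has a neighbour $y$ of degree~3 in another maximal 3-patch of~$G_3$. If $F'\ne F$ were a 3-patch with $N(F')=N(F)$, then $F\cup F'\cup\{y\}$ would be a 3-patch containing both $x$ and~$y$, which is impossible.
\end{proof}

From now on we work in~$G^*$. By Lemma~\ref{lift}, applied to the 1-subdivision of~$K_h$, it has no $K_{h'}$ minor. In~$G^*$, let us require the branch sets of cylinders to be $15p$-big. They are then $5p$-big in~$G$: given $Y\sub V(G)$, replace each of its vertices outside $A^*\cup U^*$ by the at most three neighbours in $U^*$ of its component. Lemmas \ref{lift} and~\ref{apex} therefore give:
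\begin{equation}\label{nosheaf}
\text{\em There is no $m_0$-sheaf in $G^*$.}
\end{equation}

\section{The invariant surface}\label{sec:surface}

Call a chart of $G^*$ \emph{normal} if every flap has a neighbour in~$A$. Normal charts exist. Indeed, in the chart given by Theorem~\ref{RS} any other flap is a 3-patch. By Lemma~\ref{reduce} we can draw it in place of the new vertex provided for its three neighbours, and make its vertices into nodes.

Fix a normal chart of minimum weight. By (S2), its drawing of $H$ is 2-cell. A vertex is \emph{clean} if it is a node, lies in no vortex, and has no neighbour in $A$ or in a flap. A clean vertex has the same edges in $H$ as in~$G^*$.

\begin{lem}\label{clean}
There is a bounded $b_1$ such that fewer than $b_1$ rings of any cylinder in $G^*$ contain a vertex that is not clean.
\end{lem}

\begin{proof}
By Lemma~\ref{rings} it suffices to consider vortex-free cylinders. A ring of such a cylinder that is not clean is joined to $A$ by an edge, or by a path through a single flap. If there are many such rings, we can choose $m_0+1$ of them that are far apart and joined to the same $a\in A$. A flap meets at most three rings, because each of these contains one of its neighbours. So between any two consecutive chosen rings there are $L$ consecutive rings avoiding all our paths to~$a$. These form a sheaf, in which $B=B'$ consists of the paths and the other rings. This contradicts~\eqref{nosheaf}.
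\end{proof}

Put $n_0:=5(b_1+p)+2$. A node $v$ is \emph{deep} if there is an $n_0$-cylinder whose rings contain cycles $D_1,\dots,D_{n_0}$ of~$H$, in this order, bounding closed discs $\Delta_1\sub\dots\sub\Delta_{n_0}$ such that $v$ lies in the interior of $\Delta_1$ and all the vertices of $H$ in $\Delta_{n_0}$ are clean.

Our next lemma is a local version of Whitney's theorem. The idea of exploiting that optimal near-embeddings must largely agree is also central to~\cite{LPPS2}.

\begin{lem}\label{whitney}
Let $v$ be deep and $\gamma\in\Gamma$. Then $\gamma v$ is clean, the faces of $H$ at $v$ are bounded by cycles of~$G^*$, and $\gamma$ maps these to the boundaries of the faces at~$\gamma v$.
\end{lem}

\begin{proof}
Let $P$ be the subgraph drawn in some~$\Delta_j$, or in the closed annulus between $D_i$ and~$D_j$, where $1<i<j<n_0$. We first note the following.
\begin{equation}\label{periph}
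\parbox{0.83\textwidth}{\em Every face of $H$ in this disc or annulus that does not touch its boundary is bounded by an induced non-separating cycle of~$P$.}
\end{equation}
Otherwise some closed curve through that face meets $P$ in at most two vertices and has vertices on both sides. The columns of the cylinder provide three disjoint $D_i$--$D_j$ paths, so one side contains no boundary cycle. Then $G^*$ is not 3-connected, a contradiction.

Extend the branch sets of the cylinder until they cover~$G^*$. Since rings are connected, all the vertices between $D_{i-2}$ and $D_{i+2}$ lie in the rings $i-2,\dots,i+2$. The image of our cylinder under $\gamma$ is a cylinder. So by Lemma~\ref{clean} there are $p+1$ disjoint annuli of this form whose subgraphs $P$ have clean images. By~(S1), one of these images $\gamma P\sub H$ has a planar regular neighbourhood. Let $D=D_i$ be the middle cycle of this~$P$. By \eqref{periph} and~(S3), the faces at the vertices of $D$ are mapped to facial cycles of~$\gamma P$. These bound faces of~$H$, since all the edges at their vertices lie in~$\gamma P$. Hence the images of the edges that leave $D$ into $\Delta_i$ leave $\gamma D$ on one side, and all its other edges leave it on the other side.

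Let $I$ be the image of the set of vertices in the interior of~$\Delta_i$. All its neighbours lie on~$\gamma D$, so every flap is either contained in~$I$ or neither meets nor is adjacent to it. We now build a new chart. Delete $I$ from the apex set, the nodes, the vortices and the flaps, delete the images of the chords of $D$ in~$\Delta_i$, and discard any vortex that has become empty. What remains of $H$ is a connected graph $H^-$ in which $\gamma D$ is a facial walk. Cap a regular neighbourhood of~$H^-$. In the cap bounded by $\gamma D$, draw $I$ and the deleted chords as their preimages are drawn in~$\Delta_i$, making all the vertices of $I$ into nodes.

The result is a normal chart, and none of the three summands of the weight has increased. So none has decreased. Thus $I\cap A=\es$, no vortex was discarded, and $H^-$ is 2-cell embedded in~$\Sigma$ by~(S2). Let $\Delta'\sub\Sigma$ be the face of $H^-$ bounded by~$\gamma D$ from which we deleted the edges at~$\gamma D$. It is a disc containing no~$\omega_i$, so the nodes in it lie in $I$ and in no vortex. As $I$ has no neighbour in~$A$, and so by normality contains no flap, these nodes are clean. Following paths from $\gamma D$ through~$I$, we see that all of $I$ lies in~$\Delta'$.

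Hence the closure of $\Delta'$ holds a plane drawing of the image of the graph in~$\Delta_i$, and nothing else. The lemma now follows from \eqref{periph} and~(S3).
\end{proof}

Next, we show that all nodes are deep except near boundedly many points.

\begin{lem}\label{deep}
There are bounded $m,Q,r$ such that among any $m+1$ nodes whose $Q$-distances from each other and from $\Omega$ exceed~$r$, at least one is deep.
\end{lem}

\begin{proof}
Put $m:=pm_0+5p+2$. Choose $n$, $q$ and $Q$ in this order, each large in terms of all the earlier constants, and put $r:=2n+10$. Suppose $x_0,\dots,x_m$ are nodes as stated, none of them deep.

For a node $x$ define a \emph{$q$-core} as follows. If no $q$-patch avoiding $A$ contains~$x$, take~$\{x\}$. Otherwise take $N[K]\sm A$ for a maximal such patch~$K$; this is larger than~$K$, since $K\ne\beta(A)$. In either case the core lies in no $q$-patch avoiding~$A$. So fewer than $q-p$ other vertices cannot separate two $q$-cores in $G^*-A$. The $q$-cores and $Q$-cores of the $x_i$ are vortex-free and far apart. By Menger's theorem, those of distinct $x_i$ are joined by $q-p$ and $Q-p$ lanes, respectively. Let $Z_i$ be a $q$-core of~$x_i$.

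\smallskip
\emph{We first find an annulus near each of $x_1,\dots,x_m$.} Fix $i\ge1$. By Lemma~\ref{strip} there is a wide strip between $Z_i$ and~$Z_0$. Let the \emph{level} of a vertex of $H$ be the least number of faces in a chain of faces joining it to~$Z_i$. The vertices of level at most $n$ form a set $X_i$ that is connected in~$J$, and these sets are disjoint for different~$i$.

For $1\le j\le n$ consider the faces that have a vertex of level less than~$j$. Their boundary modulo~2 is an edge-disjoint union of cycles whose vertices have level exactly~$j$. An arc in general position running through the strip from $Z_i$ to $Z_0$ crosses one of these cycles, $C_j$ say, an odd number of times. So does every other such arc, and hence $C_j$ meets every lane of the strip.

At most $p$ of the disjoint cycles $C_j$ are one-sided. Cut $\Sigma$ along the others. At most two of the pieces are discs, since every disc contains $x_i$ or~$x_0$. By Euler's formula, the pieces other than annuli therefore have at most $4p+2$ boundary circles in all. So many of the $C_j$ lie in a closed annulus, bounded by two of them, that avoids $\Omega$ and $x_0,\dots,x_m$. Every lane of the strip starts outside this annulus and meets its middle cycle. Hence one of its two halves is crossed by at least half of the lanes. Call this half~$R_i$.

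Put $s:=15p+1$. By (S5) there is a model of $C_{2\ell s}\Box P_{(n_0+L+2)s}$ in $R_i$ whose rings contain essential cycles. Lift it to $G^*-A$ by Lemma~\ref{lift}, and merge its branch sets in blocks of $s\times s$. These blocks are $15p$-big. Indeed, a set $Y$ of at most $15p$ vertices avoids one of the $s$ old rings through a given block, and it avoids the interior of some lane crossing~$R_i$. That ring and that lane meet, and the component of $G^*-A-Y$ containing them meets or is adjacent to both $Z_i$ and~$Z_0$. As $x_i$ and $x_0$ are far apart, this component is not small, so it lies in~$\beta(Y)$. We thus have an $(n_0+L+2)$-cylinder whose trace lies in~$R_i$.

\smallskip
\emph{We now show that most of the $R_i$ surround discs.} For $j\ne i$, the connected set $X_j$ contains $x_j\notin R_i$ and avoids the boundary of~$R_i$. So it avoids~$R_i$, and the annuli are disjoint. Corollary~\ref{avoid}, applied to $Q$-cores of $x_i$ and~$x_j$ and to chains of $n+1$ $q$-links, gives an $x_i$--$x_j$ path in $J$ that avoids all the other sets~$X_t$. It therefore avoids all the other annuli.

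Form a connected multigraph whose vertices are the components of $\Sigma\sm\bigcup_i R_i$ and whose edges are the~$R_i$. We have just seen that any two of its edges share an end. Its spanning trees are therefore stars, and they omit at most $p$ edges. So at least $m-3p$ edges are pendant. At most $2p+1$ of their leaves fail to be discs or meet $\Omega\cup\{x_0\}$. For each of the more than $pm_0$ other~$i$, the disc surrounded by $R_i$ contains~$x_i$, because its boundary is crossed an odd number of times by an arc from $x_i$ to~$x_0$.

\smallskip
\emph{Finally, we find a sheaf.} For these~$i$, number the rings of the cylinder in $R_i$ from the inside, and let $\Delta^i_j$ be the disc bounded by an essential cycle in the $j$th ring. As $x_i$ is not deep, $\Delta^i_{n_0}$ contains a node that is not clean. It lies in no vortex, so it is joined to $A$ by an edge or through a flap. Keep $m_0$ indices $i$ for which it is joined to the same $a\in A$.

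For these, take the rings $n_0+2,\dots,n_0+L+1$ as cylinders. Let $B_i$ consist of ring $n_0+1$ and the nodes in~$\Delta^i_{n_0+1}$. Let $B'$ consist of the last rings, joined outside their discs by segments of the $x_i$--$x_j$ paths found above. Lift the traces of all these sets to $G^*-A$ by Lemma~\ref{lift}. The flaps leading to $a$ have all their nodes of attachment in the~$B_i$, so we can use them and $a$ to unite the $B_i$ into a connected set~$B$. This is an $m_0$-sheaf, contrary to~\eqref{nosheaf}.
\end{proof}

Let $N_0$ be the set of those vertices of $G^*$ that are not the image of a deep vertex under any $\gamma\in\Gamma$. Call a face of $H$ \emph{true} if it has a vertex in $V(G^*)\sm N_0$. By Lemma~\ref{whitney}, the vertices outside $N_0$ are clean, and the true faces are bounded by cycles of $G^*$ which $\Gamma$ permutes.

The set $N_0$ may be scattered over many places, so we let it grow. Let $N_{j+1}$ be the union of~$N_j$, of the true faces meeting~$N_j$, and of those sets $N[K]$ meeting $N_j$ for which $K$ is a $Q$-patch. All the $N_j$ are invariant. Let $M$ be a maximal set of nodes in $N_0$ at $Q$-distance more than $r$ from each other and from~$\Omega$. By Lemma~\ref{deep} we have $|M|\le m$. Moreover:
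\begin{equation}\label{chain}
\parbox{0.83\textwidth}{\em For $j\ge r$, every node in $N_j$ is joined to $M\cup\Omega$ by a chain of at most $j+r$ $(Q+p)$-links contained in $N_j\cup\Omega$.}
\end{equation}
For a node in~$N_0$, take a shortest chain of $Q$-links to $M\cup\Omega$; its $i$th link lies in $N_i\cup\Omega$. It remains to join every $v\in N_{i+1}\sm N_i$ to a node in $N_i$ by one link in~$N_{i+1}$. This is clear if $v$ lies on a true face meeting~$N_i$. If not, there is a path from $v$ to $N_i$ whose interior is non-empty, avoids $N_i$ and lies in a $Q$-patch~$K$. This interior is clean, so the path ends in a node. The component of $K\sm A$ containing the interior provides the link.

Put $j_1:=r+m+2p+2$. On a path starting outside~$N_j$, the first vertex in $N_j$ is a node. So \eqref{chain} and Corollary~\ref{avoid} give a bounded $a$ with the following property.
\begin{equation}\label{few}
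\parbox{0.83\textwidth}{\em If $r\le j\le j_1$ and $Z,Z'$ are disjoint connected sets avoiding~$N_j$, then $G^*$ has no $a$ disjoint $Z$--$Z'$ paths that all meet~$N_j$.}
\end{equation}

\begin{lem}\label{block}
Let $q$ be any large enough constant. Then there is a $q$-big cycle avoiding~$N_{j_1}$. For $r\le j\le j_1$, all the $q$-big cycles avoiding $N_j$ lie in one block $S_j$ of $G^*-N_j$.
\end{lem}

\begin{proof}
By the grid theorem and Lemma~\ref{clean} there is a very long clean cylinder with $2q$-big branch sets that avoids~$M$. Contract its branch sets in~$\Sigma$, and cut it into many long pieces. By (S1) and~(S3), in all but $p$ of the pieces every quadrangle away from the two ends is a facial walk of the entire contracted cylinder. Only boundedly many of its facial walks fail to bound a disc avoiding $M\cup\Omega$. So the quadrangles of some long piece tile an annulus avoiding $M\cup\Omega$, and its rings contain essential cycles~$D_i$.

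A face cannot cross any~$D_i$. If $K$ is a $(Q+p)$-patch, then $N[K]$ meets at most $Q+p$ rings, since none of them lies in~$K$. By~\eqref{chain}, the middle part of the annulus therefore avoids~$N_{j_1}$. There, $D_{i-1}\cup D_{i+1}$ separates ring $i$ from ring $i+2$ in~$G^*$. So this union is $2q$-big, and one of its two cycles is $q$-big.

If two $q$-big cycles lie in different blocks of $G^*-N_j$, they are separated there by a set $Y$ of at most one vertex. In $G^*-Y$ there are $q$ disjoint paths between what remains of them. These all meet~$N_j$, contrary to~\eqref{few}.
\end{proof}

The blocks $S_j$ are invariant subgraphs of both $G^*$ and~$H$, and $S_{j+1}\sub S_j$. Let $\Phi_j\sub\Sigma$ be the surface with boundary formed by a regular neighbourhood of~$S_j$ and those faces of $S_j$ that are faces of~$H$. Its boundary circles follow closed walks in~$S_j$, which we call \emph{holes}.

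\begin{lem}\label{holes}
For some $j$ with $r\le j<j_1$, the holes of $S_j$ are at most $m+2p$ disjoint cycles.
\end{lem}

\begin{proof}
Since $G^*$ is 2-connected, every component of $G^*-V(S_j)$ meets~$N_j$. Hence every component of $\Sigma\sm\Phi_j$ contains a node of~$N_j$, and by \eqref{chain} it contains a point of $M\cup\Omega$. So $\chi(\Phi_j)\ge2-m-2p$, and there are at most $m+2p$ holes.

Suppose a vertex $x$ occurs twice on the holes of~$S_j$. Consider an edge of a hole at~$x$, and the face of $H$ on the side of this edge that faces the hole. It is a true face whose boundary cycle does not lie in the block~$S_j$, so it meets~$N_j$. Hence $x\in N_{j+1}$. Cut $\Phi_j$ along an arc through $x$ joining its two occurrences. This raises the Euler characteristic by~1, and leaves the surface connected because $S_j$ is 2-connected. We may take $\Phi_{j+1}$ to lie in the interior of the cut surface. No component of its complement there is a disc, since $\Phi_j$ avoids $M\cup\Omega$. Hence $\chi(\Phi_{j+1})\ge\chi(\Phi_j)+1$. This can happen for at most $m+2p$ consecutive values of~$j$.
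\end{proof}

Let $S:=S_j$ for this~$j$, with holes $C_1,\dots,C_l$. Capping $\Phi_j$ gives a 2-cell embedding of $S$ in a surface of genus at most~$p$. The true faces determine the cyclic order of the edges at each vertex of~$S$, and how the orders at adjacent vertices fit together. So $\Gamma$ acts on the barycentric subdivision of this embedding, permuting the caps. In particular, it acts on the surface by homeomorphisms.

\section{Vortices}\label{sec:vortex}

It remains to decompose what lies behind the holes. For a linearly ordered boundary, closest separators do this canonically. The difficulty is that $\Gamma$ may rotate a hole.

\begin{lem}\label{vortex}
For every $d\ge1$ there is a $d'$ with the following property. Let a finite group act on a graph~$R$, preserving up to reversal a cyclic order on a set of at least three vertices, the \emph{terminals}. Suppose there are no $d+1$ disjoint paths between complementary intervals of terminals. Then there are an invariant set $Y$ and for every terminal $x$ a set $B_x\ni x$, all of size at most~$d'$ and with $\gamma B_x=B_{\gamma x}$, such that for $U:=Y\cup\bigcup_xB_x$
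\begin{enumerate}[\rm(i)]\itemsep=0pt
\item for every $v\in U\sm Y$, the terminals $x$ with $v\in B_x$ form an interval;
\item every edge of $R[U]-Y$ lies in some~$B_x$;
\item every component of $R-U$ has all its neighbours in some $Y\cup B_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Space the terminals evenly on a circle. Our group acts on it through a cyclic or dihedral group~$\Lambda$, of order $n$ say. Cut the circle at $n$ points into open \emph{segments} which $\Lambda$ permutes simply transitively. For an arc~$I$, let $Y(I)$ be the separator between the terminals in $I$ and the other terminals that is closest to the former; then $|Y(I)|\le d$. Let $K(I)$ be the set of vertices reachable from $I$ in $R-Y(I)$. Every vertex in $Y(I)$ is a terminal in $I$ or has a neighbour in~$K(I)$. By submodularity and minimality,
\begin{equation}\label{touch}
\text{\em if $K(I)$ and $K(I')$ meet or are adjacent, then $I\cap I'\ne\es$.}
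\end{equation}

We first cut the segments apart. If $n\le100d$, let $Y$ consist of the sets $Y(\sigma)$ for all segments~$\sigma$ and the terminals at cut points, and put $Z:=\es$ and $B'_x:=\es$ for all~$x$.

Suppose now that $n>100d$. A \emph{window} is an open arc made up of $8d$ consecutive segments and the cut points between them. The \emph{windows of} a vertex $v$ are the windows $I$ with $v\in K(I)$. Call $v$ \emph{remote} if it has none. Let $Y$ be the separator between the terminals and the remote vertices that is closest to the terminals. Some $\lceil n/7d\rceil$ windows cover the circle, and the union of their sets $Y(I)$ is such a separator. Hence $|Y|\le n/7+d<n/2$.

In fact $|Y|\le3d$. For the stabilizer of any $y\in Y$ has index less than~$n/2$, so its image in $\Lambda$ contains a non-trivial rotation. By Menger's theorem there are $|Y|$ disjoint paths from the terminals to~$Y$. Apply a random group element to them, and fix a half-open semicircle~$E$. By that rotation, the path ending at $y$ starts in $E$ with a probability between $1/3$ and~$2/3$. Now $Y(E)$ meets either all the paths to $y$ from terminals in~$E$ or all those from the other terminals. So each of our disjoint paths meets $Y(E)$ with probability at least~$1/3$, which gives $|Y|\le3d$.

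Let $W$ be the union of the components of $R-Y$ that contain terminals. Every vertex of $W$ has a window. Let $Z$ consist of those vertices of $W$ that are terminals at cut points or lie in $Y(I)$ for some segment or window~$I$. For each terminal $x$ put
$$B'_x:=\{\,z\in Z:\text{some window of $z$ lies within $8d$ segments of $x$}\,\}.$$
By~\eqref{touch}, any two windows of equal or adjacent vertices meet. So each $z\in Z$ lies in the sets $B'_x$ of an interval of terminals, which contains $z$ if $z$ is a terminal, and adjacent vertices of $Z$ lie in a common~$B'_x$. Likewise, if $z\in Y(I)$ then $I$ meets every window of~$z$, and so $|B'_x|=O(d^2)$. Every component $D$ of $W-Z$ lies in $K(I)$ for some window~$I$. Then $I$ contains all the terminals in~$D$, and $N(D)\sub Y\cup B'_x$ for every terminal $x\in I$.

In both cases, the terminals in any component of $R-Y-Z$ now lie in a single segment. Orient one segment, and transport this orientation to the others by~$\Lambda$. Consider a segment~$\sigma$, with terminals $x_1,\dots,x_t$ in this order. Let $R_\sigma$ be the union of the components of $R-Y-Z$ that contain some~$x_i$, with the $x_i\in Y\cup Z$ added as isolated vertices. Let $Y_i$ be the separator in $R_\sigma$ between $\{x_1,\dots,x_i\}$ and $\{x_{i+1},\dots,x_t\}$ that is closest to the former, and put $Y_0:=Y_t:=\es$. These sets have size at most~$d$. By submodularity the corresponding separations increase with~$i$, so they define a path-decomposition of $R_\sigma$ with $x_i$ in its $i$th part. Put
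$$B_{x_i}:=B'_{x_i}\cup\{x_i\}\cup Y_{i-1}\cup Y_i,$$
and $B_x:=B'_x\cup\{x\}$ for the terminals $x$ at cut points. Then (i)--(iii) hold, and the construction commutes with our group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $R$ arise from $G^*$ by deleting the edges of~$S$ and those of its vertices that lie on no hole. As $S$ is a block of $G^*-N_j$, every path in $R$ between two distinct vertices on holes meets~$N_j$. By~\eqref{few} there are therefore fewer than $d:=a(m+2p)$ disjoint paths in $R$ from any interval of a hole, or from an entire hole, to the remaining vertices on holes.

For each $i$ take the separator in $R$ between $C_i$ and the other holes that is closest to~$C_i$, and let $A_1$ be the union of these separators. Let $R_i$ be the union of the components of $R-A_1$ that meet~$C_i$, with the vertices in $V(C_i)\cap A_1$ added as isolated vertices. These graphs are disjoint. For one $i$ in each orbit, apply Lemma~\ref{vortex} to $R_i$ and its stabilizer, with terminals~$V(C_i)$. Transport the result to the rest of the orbit.

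Let $A_2$ be the union of $A^*$, $A_1$ and all the sets $Y$ obtained, and let $U$ consist of $V(S)$, $A_2$ and all the sets~$B_x$. Every component of $G^*-U$ has its neighbours in $A_2$ or in some $A_2\cup B_x$, so it has boundedly many. It is small, because it avoids $S$ and we may choose $q$ in Lemma~\ref{block} to exceed this bound. By Lemma~\ref{reduce}, the components of $G-U$ are thus $k_0$-patches for some bounded~$k_0$.

The graph $\torso GU-A^*$ is the torso of $G^*$ on $U\sm A^*$. So every edge of $\torso GU-A_2$ lies in $S$ or in some~$B_x$. The apex set~$A_2$, the embedding of~$S$, and the bags $B_x\sm A_2$ form the desired equivariant near-embedding.
\end{proof}

\section{From tangles to \td s}\label{sec:global}

The \emph{torso} of a part $V_t$ of a \td\ is, as usual, the graph obtained from $G[V_t]$ by making its adhesion sets complete. A \emph{branch} at $t$ is the set of those vertices outside $V_t$ that lie in the parts of one component of the decomposition tree minus~$t$. The decomposition is invariant if $\Gamma$ acts on its tree so that $\gamma V_t=V_{\gamma t}$.

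\begin{thm}\label{tot}{\rm\cite[Theorem~4.5]{CDHH}}
For every~$\theta$, every graph has a canonical \td\ of adhesion less than $\theta$ that distinguishes all its tangles of order~$\theta$.
\end{thm}

We cannot simply refine this decomposition. One surface can accommodate many tangles, and making the separators between them complete may destroy its embedding. Instead, we use Theorem~\ref{tot} to find an invariant place at which to take the next step of a recursion.

\begin{thm}\label{main}
For every $h$ there is a $k$ such that the following holds for every graph $G$ without a $K_h$ minor and every group $\Gamma$ of automorphisms of~$G$. There is a $\Gamma$-invariant \td\ of~$G$, of adhesion at most~$k$, in which the torso at every node $t$ either has tree-width at most~$k$ or has a $k$-near-embedding that is equivariant under the stabilizer of~$t$.

In particular, such decompositions and near-embeddings can be assigned to all graphs without a $K_h$ minor so as to commute with graph isomorphisms.
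\end{thm}

\begin{proof}
For the last assertion, take one graph of each isomorphism type with its full automorphism group, take one near-embedding for each orbit of nodes, and transport these along isomorphisms.

Let $k_0$ and $\theta$ be as in Theorem~\ref{local}, and put $\kappa:=2(\theta+k_0)$. We show that, given any invariant set $X$ of at most $\kappa$ vertices, the decomposition can be chosen with a fixed root whose part contains~$X$, where $X$ counts as a further adhesion set. We apply induction on $|G|+|G-X|$.

It suffices to find an invariant root part $U\supseteq X$ and an invariant family of pairs $(C,X_C)$ as follows. The sets $C$ are disjoint and cover $V(G)\sm U$; we have $N(C)\sub X_C\sub U$ and $|X_C|\le\kappa$; every instance $(G[C\cup X_C],X_C)$ is smaller than $(G,X)$; and making $X$ and all the $X_C$ complete turns $G[U]$ into a torso as required. For then we can apply the induction hypothesis to one pair in each orbit, with its stabilizer, and transport the result. If $G-X$ is empty or disconnected, or some vertex of $X$ has no neighbour in it, we take $U:=X$ and the components of $G-X$ with their neighbourhoods. Assume that this is not the case.

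Take the decomposition from Theorem~\ref{tot}. Subdivide every edge of its tree by a node whose part is the corresponding adhesion set, so that every invariant subtree has a fixed node. The nodes $t$ with $V_t\not\sub X$ form a subtree, and their parts cover~$G$. Those among them at which no branch contains more than half of $X$ form a non-empty invariant subtree. Let $t$ be a fixed node of the latter. At most one tangle of order $\theta$ points to~$t$.

If there is such a tangle~$\tau$, it is invariant. Let $U'$ be the set provided for it by Theorem~\ref{local}. Suppose first that every component $F$ of $G-U'$ contains at most $\kappa/2$ vertices of~$X$. Then we take $U:=U'\cup X$ and the pairs $\big(F\sm X,\,N(F)\cup(F\cap X)\big)$. These are smaller instances, since $N[F]$ avoids $\beta(N(F))$. Adding $X$ to the apex set gives the required near-embedding.

Otherwise a unique component $D$ of $G-U'$ contains more than $\kappa/2$ vertices of~$X$, and we put $Y:=N(D)$. If no tangle points to~$t$, we put $D:=V(G)$ and $Y:=\es$. In both cases we take
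$$U:=(V_t\cap D)\cup Y\cup X$$
and the components $C$ of $G-U$ with $X_C:=N(C)$. If $C\sub D$, then $C$ lies in a branch at~$t$, so $|N(C)|\le\theta+k_0+\kappa/2=\kappa$. If not, then $N(C)\sub Y\cup(X\sm D)$, and again $|N(C)|\le\kappa$.

These instances are smaller because $U\ne X$. If no tangle points to~$t$, this holds by the choice of~$t$. Otherwise $U=X$ would imply $Y\sub X$. The distinct components $D$ and $\beta(Y)$ of $G-Y$ would then both meet $G-X$, which is connected.

It remains to bound the tree-width of the root torso. Let $G'$ arise from $G$ by contracting the sets $C$ and deleting $X\cup Y$. Suppose $G'$ has a $3\theta\times3\theta$ grid minor. Since the contracted vertices are independent, each of its rows meets $V_t\cap D$. So its tangle in $G$ points into no branch at~$t$, and must be~$\tau$. But then $\beta(Y)$ meets~$D$, a contradiction. Hence $G'$ has bounded tree-width. In a \td\ witnessing this, replace each contracted vertex by its at most $\kappa$ neighbours, and add $X\cup Y$ to every part. This is a \td\ of bounded width of the root torso.
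\end{proof}

Theorem~\ref{main} reduces questions about the symmetries of graphs with an excluded minor to questions about graphs of bounded tree-width and about groups acting on surfaces. For example, it yields at once the following form of a result announced by Babai~\cite{Babai}.

\begin{cor}
For every $h$ there is a $w$ such that every connected vertex-transitive graph of tree-width more than $w$ and without a $K_h$ minor embeds in a surface of Euler genus at most~2 so that its automorphism group acts on this surface.
\end{cor}

\begin{proof}
In the decomposition from Theorem~\ref{main}, the nodes with non-empty parts form an invariant subtree. The part or adhesion set at its centre is invariant and non-empty, so it is all of~$V(G)$. For $w\ge k$ it is a part, and its torso has an equivariant $k$-near-embedding whose apex set must be empty. If there is a distinguished face, then every vertex lies on one, and the tree-width is bounded as in the proof of Lemma~\ref{bidim}. So $G$ itself is embedded, in a surface of genus at most~$k$ on which a group of order at least $|G|$ acts faithfully. By Hurwitz's bound, this surface has Euler genus at most~2 if $w$ is large.
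\end{proof}

We have made no attempt to keep $k$ small, or to compute our decompositions efficiently. In view of~\cite{GSW}, it is natural to ask whether Theorem~\ref{main} holds with $k$ polynomial in~$h$.

\end{document}
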